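\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bX}{\mathbf X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\RM}{\mathbb R\overline{\mathcal M}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUa}{\mathrm{MU}_{\mathrm{alg}}}
\newcommand{\ev}{\mathrm{ev}}
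\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title[Morava $E$-theory and deformations of ruled varieties]{Gromov--Witten invariants in Morava $E$-theory and deformations of ruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a ruled smooth projective variety of any dimension. We prove that every deformation of $X$ on which the algebraic cobordism classes of $X$ remain algebraic has unirulings of coprime degrees. This holds over arbitrary subfields of $\CC$, and also when we only assume that $X\times\PP^1$ is rational. The proof evaluates the derived stacks of stable maps in Morava $E$-theory of large height. As an application, $X\times\PP^1$ is irrational for every smooth complete intersection $X$ of odd dimension $n\geq3$, unless $X$ is cut out by at most $(n+1)/2$ quadrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

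Uniruledness is invariant under smooth projective deformations. Koll\'ar and Ruan found an enumerative reason for this: it is detected by a genus zero Gromov--Witten invariant with a point insertion \cite{Ru}. Rationality behaves differently. It specializes \cite{KT}, but Hassett, Pirutka and Tschinkel constructed smooth families with both rational and irrational fibres \cite{HPT}. Accordingly, the degeneration methods of Koll\'ar \cite{Ko} and Voisin \cite{Vo} give theorems about very general fibres. They now cover the very general hypersurfaces of all degrees at least four \cite{Sch,Ho,BBPZ}, but they do not say which fibres are the exceptions.

In \cite{HPT}, the fibres known to be rational carry algebraic cycles that the very general fibre lacks. This suggests the following question.

\medskip
\emph{What remains of rationality under a deformation which preserves the algebraic cycles?}
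\medskip

Gromov--Witten theory is a natural tool here. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} combined it with Hodge theory to prove that the very general cubic fourfold is irrational. Their invariants have coefficients of characteristic zero, and their method requires information about all possible centres of blow-ups, which is hard to obtain in large dimension.

Mann and Robalo \cite{MR} showed that the genus zero theory exists at the level of correspondences of derived stacks, before a cohomology theory is chosen. Choosing $K$-theory gives the integral invariants of Givental and Lee. We choose Morava $E$-theory, the analogue of $p$-adic $K$-theory at higher height. At large height, its invariants modulo the maximal ideal detect zero-cycles of degree prime to $p$. This gives an answer to the question in all dimensions.

\subsection{Main results}

A variety is \emph{ruled} if it is birational to a product $S\times\PP^1$. A \emph{uniruling of degree $d$} of $X$ is a dominant rational map $S\times\PP^1\dashrightarrow X$ which is generically finite of degree $d$.

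\begin{thm}[See \S\ref{ss:uni}]\label{thm:A}
Let $X$ and $X'$ be two fibres of a smooth projective family of connected complex varieties over a connected base. Assume one of the following.
\begin{enumerate}
\item[(a)] The groups $H^{2i}(X',\ZZ)$ are generated by algebraic cycles.
\item[(b)] The cohomology of $X'$ is torsion free, $X'$ satisfies the integral Hodge conjecture, and transport along some path takes the algebraic classes of $X$ to Hodge classes of $X'$.
\end{enumerate}
If $X$ is ruled, or if $X\times\PP^1$ is rational, then the degrees of the unirulings of $X'$ have greatest common divisor $1$.
\end{thm}

Thus a single fibre as in (a), whose unirulings all have degree divisible by some prime, forces \emph{every} fibre to be irrational. A single such fibre satisfying the first two conditions of (b) confines the rational fibres to the Noether--Lefschetz locus.

The precise result allows the two fibres to be defined over different fields. Let $k$ and $k'$ be subfields of $\CC$. Let $X/k$ and $X'/k'$ be smooth, projective and geometrically connected, of dimension $n\geq1$. A \emph{deformation from $X$ to $X'$} is a smooth projective complex family with fibres $X_\CC$ and $X'_\CC$, together with a path between the two points of the base. It identifies the complex cobordism rings $\MU^*(X(\CC))$ and $\MU^*(X'(\CC))$. For a closed subset $Y\subseteq X'$, let
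\[
\MUa(Y)\subseteq \MU^*(X'(\CC))
\]
be the $\MU^*$-module generated by the classes $[Z\to X']$, where $Z$ is smooth and projective over $k'$ and maps into $Y$.

Recall that two points of $X'$ with values in a field $K$ are \emph{$R$-equivalent} if they are joined by a chain of morphisms $\PP^1_K\to X'$. We say that a point of $X'(K)$ \emph{moves into $Y$ at $p$} if it becomes $R$-equivalent to a point of $Y$ over a finite extension of $K$ of degree prime to $p$.

\begin{thm}[See Section \ref{s:proof}]\label{thm:B}
Fix a deformation from $X/k$ to $X'/k'$, a prime $p$ and a closed subset $Y\subsetneq X'$. Assume that:
\begin{enumerate}
\item for every non-dominant morphism $Z\to X$ from a smooth projective $k$-variety, the class $[Z\to X]$ lies in $\MUa(Y)\otimes\ZZ_{(p)}$;
\item $X\times\PP^1$ is birational over $k$ to a product $S\times\PP^2$.
\end{enumerate}
Then the generic point of $X'$ moves into $Y$ at $p$.
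\end{thm}

Condition (2) holds if $X$ is ruled, and it holds if $X\times\PP^1$ is rational. For $k'=\RR$ and $p=2$, the conclusion implies that $Y$ meets every connected component of $X'(\RR)$. This is easy to contradict, and gives the following application.

\begin{cor}[See \S\ref{ss:ci}]\label{cor:C}
Let $X$ be a smooth complete intersection of dimension $n\geq2$ in projective space over a field $k$ of characteristic zero, given by $r\geq1$ equations of degree at least $2$. Assume that one of them has degree at least $3$, or that $r>\lceil n/2\rceil$. If $n$ is even, assume that every $k$-cycle of dimension $n/2$ is homologous to a multiple of a linear section. Then $X\times\PP^1$ is not birational to any product $S\times\PP^2$. In particular, it is not rational.
\end{cor}

For cubic threefolds, the irrationality of $X\times\PP^1$ is proved in \cite{GX}. The bound on $r$ is sharp, as one sees by projecting a general intersection of $r$ quadrics containing a $\PP^{r-1}$ from that space. One cannot replace $\PP^1$ by an arbitrary projective space, since Tschinkel and Zhang \cite{TZ} constructed stably rational smooth cubics in every dimension.

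\subsection{Plan of the Paper}

A ruling is a curve count equal to $1$ on a blow-up of $X$. We would like to turn it into a count on $X$ which is nonzero modulo $p$, and then deform that count to $X'$. There are two difficulties. Stacks of stable maps have automorphism groups of order divisible by $p$. Moreover, the curves meet the centres of the blow-up in many unordered points, so we cannot divide by factorials.

Section \ref{s:E} deals with both. Morava $E$-theory has pushforwards along Deligne--Mumford stacks, and it has power operations. The use of Morava theories to integrate over orbifolds is due to Cheng \cite{Ch} and, in Gromov--Witten theory, to Abouzaid, McLean and Smith \cite{AMS}; see also \cite{Ya} for torus localization. Power operations play the role that they have in Givental's permutation-equivariant quantum $K$-theory \cite{Gi2}. The main point of the section is Proposition \ref{prop:alg}: these pushforwards are combinations of classes of subvarieties of the coarse space, defined over the ground field.

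In Section \ref{s:W} we encode the birational map in a variety $W$ with a torus action and study its two-point function. The use of such a variety follows Hu, Li and Ruan \cite{HLR} and Iritani \cite{Ir}, and the residue formula is a version of Givental's recursion \cite{Gi1}. The curves are trees, so the centres enter only through classes on $X\times\PP^1$ itself, and not on its powers. We need to know nothing else about them.

In Section \ref{s:proof} we transport these classes to $X'$. If the conclusion of Theorem \ref{thm:B} fails, the two-point function lacks certain poles. The residue formula then contradicts the pole produced by the ruling. Section \ref{s:app} contains the applications.

\subsection{Future Directions}

We do not prove that $X'$ is ruled or rational, and the method gives no obstruction to stable rationality. We also do not know whether cobordism can be replaced by ordinary cohomology in Theorem \ref{thm:B}. This would be useful for geometrically rational varieties over non-closed fields.

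\subsection{Prerequisites}

We use the derived stacks of stable maps $\RM_{0,m}$ and their gluing morphisms as in \cite{MR}, and the fundamental classes of Khan \cite{Kh1}. Fibre products of stacks are derived.

We also use the generalized degree formula of Levine and Morel \cite[Thm.~4.4.7]{LM}. Write $\widetilde D$ for a resolution of a variety $D$. If $Z$ is smooth, projective and connected, and $Z\to D$ is surjective, then in the algebraic cobordism of $D$
\begin{equation}\label{eq:deg}
[Z]=a[\widetilde D]+\sum_i a_i[\widetilde D_i].
\end{equation}
Here the $D_i\subsetneq D$ are subvarieties and $a,a_i\in\MU^*$ are homogeneous. If $Z\to D$ is generically finite, then $a$ is its degree.

\section{Integration on derived stacks in Morava $E$-theory}\label{s:E}

\subsection{Pushforwards and power operations}

Let $E$ be the Morava $E$-theory of the Honda formal group law of height $h$ over $\FF_p$. The ring $E^0=\ZZ_p[[u_1,\dots,u_{h-1}]]$ is local, with maximal ideal $\mm$. For a derived stack $\cX$ over a subfield of $\CC$, we write $E^0(\cX)$ for the cohomology of the homotopy type of $\cX(\CC)$. There are multiplicative power operations
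\[
P_m:E^0(\cX)\longrightarrow E^0([\cX^m/S_m]).
\]
They satisfy the Cartan formula: $P_m(a+b)$ is the sum of the transfers of the classes $P_i(a)\boxtimes P_{m-i}(b)$.

By Ando \cite{An}, see also \cite{Zh}, the Honda coordinate lifts to a periodic complex orientation of $E$ which is an $H_\infty$-map. We fix it. It gives Thom classes and Euler classes $e(V)$ in degree zero, and $P_m$ takes those of $V$ to those of $V^{\boxplus m}$. Let $+_F$ be its formal group law, and $[a]x$ the formal multiples. Modulo $\mm$, the series $[a]x$ is nonzero for $a\neq0$, and $x+_Fy$ agrees with $x+y$ in degrees less than $p^h$. Consequently,
\begin{equation}\label{eq:small}
\text{the image of }\MU^{-2i}\text{ lies in }\mm\text{ for }0<i<p^h-1 .
\end{equation}

We call a morphism of derived Artin stacks of finite type \emph{admissible} if it is proper, quasi-smooth and of Deligne--Mumford type.

\begin{prop}\label{prop:push}
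An admissible morphism $f:\cX\to\cY$ has a pushforward $f_*:E^0(\cX)\to E^0(\cY)$ with the following properties.
\begin{enumerate}
\item It is functorial and $E^0(\cY)$-linear, commutes with base change, and is defined over analytic open subsets of $\cY$. It is the usual Gysin map for smooth varieties, and the transfer for finite \'etale covers.
\item Let $i:\cX'\to\cX$ be an isomorphism on truncations, with $f i$ admissible. Its relative tangent complex is $V[-2]$ for a vector bundle $V$, and $f_*\alpha=(fi)_*(\alpha\, e(V))$.
\item We have $P_m(f_*\alpha)=(f^m/S_m)_*P_m(\alpha)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use sheaves of $K(h)$-local $E$-modules in the analytic topology. Their six operations extend to Artin stacks by \cite{Kh2}. Since the diagonal of $f$ is finite, there is a natural transformation $Rf_!\to Rf_*$. We claim that it is invertible. We may assume that $\cY$ is a scheme and factor $f$ through its coarse space, which is proper over $\cY$. Locally the map to the coarse space is $[U/G]\to U/G$ with $G$ finite. There the transformation is the norm map from homotopy orbits to homotopy fixed points of $G$, which is invertible $K(h)$-locally \cite{HS}.

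The fundamental class of \cite[\S3]{Kh1} is a morphism $Rf_!E\to E$. Explicitly, let $q:\mathcal D\to\cY\times\mathbb A^1$ be the deformation to the normal bundle stack. The sheaf $Rq_!E$ restricts to $E$ over $\mathbb A^1\setminus0$. By the Thom isomorphism, it restricts to $Rf_!E$ over $0$. The fundamental class is the cospecialization from $0$ to $1$. We define $f_*\alpha$ to be the composite
\[
E\longrightarrow Rf_*E\simeq Rf_!E\xrightarrow{\ \alpha\ }Rf_!E\longrightarrow E .
\]
Properties (1) and (2) follow from the functoriality, base change and excess intersection formulas of \cite[\S3]{Kh1}.

For (3), the six operations are given by a lax symmetric monoidal functor on correspondences. External powers therefore commute $S_m$-equivariantly with $f^*$ and $Rf_!$. They preserve the counit of the adjunction $f^*\dashv Rf_!$, which is constructed from the diagonal, and hence they preserve its unit. The deformation space of $f^m$ is the $m$-th fibre power of $\mathcal D$ over $\mathbb A^1$. Cospecialization commutes with tensor products, and our Thom classes commute with $P_m$. So the $m$-th external power of each arrow above is the corresponding arrow for $f^m/S_m$.
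\end{proof}

\subsection{Torus actions}

Let $T=\Gm$, with standard character $\chi$. Let $\TT=T\times\Gm$, and let $\zeta$ be the standard character of the second factor. This factor acts trivially on all our varieties and moduli stacks. Put
\[
\lambda=e(\chi),\qquad z=e(\zeta),\qquad A=E^0(B\TT)=E^0[[\lambda,z]].
\]
Let $\Sigma\subset A$ be the multiplicative set generated by the Euler classes of the nontrivial characters. Its elements are nonzero modulo $\mm$.

A \emph{projective stack} is a quasi-smooth closed substack of a smooth proper Deligne--Mumford quotient stack with projective coarse space. For a projective $T$-stack we require the embedding to be equivariant. Stacks of genus zero stable maps to smooth projective varieties are projective, since they embed in those of a projective space.

For such a stack $\cM$, the module $E^*(\cM)$ is finite over $E^*$. This follows from the Leray spectral sequence over the coarse space and the finiteness of $E^*(BG)$ for finite $G$. By completeness, $E^0_\TT(\cM):=E^0([\cM/\TT])$ is finite over $A$. In particular its submodules are closed.

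\begin{lem}\label{lem:div}
Let $\TT$ act on a separated Deligne--Mumford stack $\cU$ of finite type. Let $\mathsf S$ be a set of characters such that the stabilizer in $\TT$ of each point is killed by a member of $\mathsf S$. Then a product of Euler classes of members of $\mathsf S$ vanishes in $E^0_\TT(\cU)$. If $\cU$ is the complement of the zero section in a vector bundle $V$, then $e(V)$ divides this product.
\end{lem}

\begin{proof}
There is a finite invariant stratification such that on each stratum some member of $\mathsf S$ is the weight of an invertible function. Its Euler class vanishes on that stratum, so the product of these classes vanishes on $\cU$. The last assertion follows from the Gysin sequence.
\end{proof}

In particular, on a $T$-fixed stack the Euler class of a \emph{moving} bundle, that is, one with no zero weight, divides a product of classes $[a]\lambda$ with $a\neq0$.

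\begin{prop}\label{prop:loc}
Let $f$ be an invariant morphism from a projective $T$-stack $\cM$ to a smooth variety. Let $N$ be the moving part of the tangent complex along the derived fixed locus $\cM^T$. After inverting the classes $[a]\lambda$,
\[
f_*\alpha=(f|_{\cM^T})_*\bigl(\alpha/e(N)\bigr).
\]
\end{prop}

\begin{proof}
We follow \cite{GP}. Embed $\cM$ in a smooth stack $\cU$, and let $i:\cU^T\to\cU$ have normal bundle $N^0$. Lemma \ref{lem:div}, applied to $\cU\setminus\cU^T$, shows that $1$ is in the image of $i_*$ after localization. Restricting to $\cU^T$ gives $1=i_*(1/e(N^0))$. Pull this back to $\cM$. The morphism $\cM^T\to\cM\times_\cU\cU^T$ is an isomorphism on truncations. Its excess bundle is the moving part $N^1$ of the normal bundle of $\cM$ in $\cU$. Since $N=[N^0\to N^1]$, Proposition \ref{prop:push}(2) concludes the proof.
\end{proof}

\subsection{Algebraic classes}

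Let $\cM$ be a projective $T$-stack over $k\subseteq\CC$. A class in $E^0_\TT(\cM)$ is \emph{algebraic over $k$} if it is an $A$-linear combination of classes $g_*c$. Here $g:\cM'\to\cM$ is an admissible morphism of projective $T$-stacks, $c$ is a monomial in the Chern classes of equivariant vector bundles, and all of these are defined over $k$.

By Proposition \ref{prop:push}(1), algebraic classes are stable under products, pullbacks and admissible pushforwards. If an algebraic class divides $d\in\Sigma$, then its inverse is an algebraic class divided by a power of $d$. Indeed, the inverse of a unit in a finite $A[1/d]$-algebra is a polynomial in that unit.

\begin{prop}\label{prop:alg}
Let $f:\cM\to X$ be an invariant morphism to a smooth projective $k$-variety. Suppose that on the truncation of $\cM$ it factors through an invariant morphism to a projective $k$-scheme $M$. If $\alpha$ is algebraic over $k$, then $f_*\alpha$ is an $A$-linear combination of the classes $[\widetilde D\to X]$, where $D$ runs over the $k$-subvarieties of $M$.
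\end{prop}

\begin{proof}
Let $H\subseteq E^0(X)$ be the $E^0$-span of these classes. By \eqref{eq:deg}, it contains the class of every smooth projective variety mapping to $M$. By \cite{LM}, it also contains the pushforward of every Chern monomial on such a variety. We may assume that $\alpha$ is a polynomial in Chern classes.

\emph{Step 1: removing the torus.} Replace $\cM$ by the associated bundle over the approximation $\PP^a\times\PP^a$ of $B\TT$, for all $a$. The coefficients of $f_*\alpha$ in $\lambda$ and $z$ are obtained by multiplying by polynomials in $\lambda,z$ and integrating over $\PP^a\times\PP^a$. So it suffices to prove the statement without a torus. This step does not change the automorphism groups of points.

\emph{Step 2: reduction to smooth stacks.} Embed $\cM$ in a smooth stack $\cU$, which we may take to be connected, and argue by induction on $\dim\cU$. If the truncation of $\cM$ is $\cU$, use Proposition \ref{prop:push}(2). Otherwise, principalize its ideal by blow-ups with smooth centres.

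For such a blow-up $\pi$, the class $1-\pi_*1$ is the pushforward from the centre of a power series in the Chern classes of the normal bundle. Indeed, deformation to the normal bundle reduces this to the universal vector bundle. By base change and induction, the contributions of the centres reduce to smooth stacks.

We may thus assume that the truncation is a divisor $\sum m_iD_i$ with smooth components. By Proposition \ref{prop:push}(2), we may replace $\cM$ by this divisor. Its fundamental class is a sum of the classes $[D_i]$ multiplied by power series in the $e(\cO(D_j))$. To see this, pull back from $[\mathbb A^s/\Gm^s]$, where the cohomology with supports in the coordinate hyperplanes is the ideal generated by their Euler classes.

\emph{Step 3: removing the automorphisms.} Now $\cM$ is smooth. Passing to a flag bundle, we may assume that there are line bundles $L_1,\dots,L_r$ on whose sum all automorphism groups act faithfully. We argue by induction on $r$. If $r=0$, then $\cM$ is a variety and we are done. Otherwise, passing to a further flag bundle, assume that $\alpha$ is a polynomial in Euler classes of line bundles.

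Let $T$ scale the total space of $L_1$. We compactify it as follows. Take the relative coarse space of the morphism from the total space of $L_1^{-1}$ to $B\Gm^{r-1}$ given by $L_2,\dots,L_r$. This does not change the complement of the zero section, where that morphism is already representable. Glue the result to $L_1$ along this complement, and resolve the singularities equivariantly.

We obtain a smooth proper $T$-stack $\cY$ which maps to $M$. One component of its fixed locus is the zero section $\cM$. On the others, the automorphism groups act faithfully on $L_2\oplus\dots\oplus L_r$. Equivariant line bundles extend from $L_1$ to the smooth stack $\cY$, so $\alpha$ extends.

Apply Proposition \ref{prop:loc} to $\cY\to X$. By induction and Step 1, the contributions of the other fixed components have coefficients in $H$. Put $y=e(L_1)$. It follows that, modulo $H$,
\[
f_*\Bigl(\frac{\alpha}{\lambda+_Fy}\Bigr)
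\]
is a power series in $\lambda$. Expand it in the $\mm$-adic completion of $(E^0(X)/H)((\lambda))$. This is possible because $y$ is nilpotent modulo $\mm$: a power of $L_1$ descends to the coarse space. The coefficient of $\lambda^{-1}$ is $f_*(\alpha\,\varphi(y))$, where $\varphi\in1+yE^0[[y]]$ does not depend on $\alpha$. Hence this class lies in $H$. Replacing $\alpha$ by $\alpha\,\varphi(y)^{-1}$ gives $f_*\alpha\in H$.
\end{proof}

Suppose now that $S_m$ acts on a projective stack $\cN$, on which $T$ acts trivially. Suppose that it permutes $m$ morphisms $\cN\to X$ and $m$ line bundles on $\cN$. Let $t\in E^0(X)\otimes A=E^0(BT\times X\times B\Gm)$. We restrict $P_m(t)$ to the diagonal copy of $BT$ and pull it back along these data. This gives a class in $E^0_T([\cN/S_m])$, which we still denote by $P_m(t)$.

\begin{lem}\label{lem:pow}
Assume that these data are defined over $k$, and that $k$ contains the $p$-th roots of unity. If $t$ is algebraic over $k$, then so is $P_m(t)$.
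\end{lem}

\begin{proof}
By Proposition \ref{prop:alg}, $t$ is a convergent sum of terms $c\,\lambda^iz^j[Z\to X]$ with $c\in E^0$. The classes $P_m(\lambda)$ and $P_m(z)$ are Euler classes. They are topologically nilpotent, so by the Cartan formula we may assume that the sum is finite, and then treat each factor separately.

The class $P_m[Z\to X]$ is algebraic by Proposition \ref{prop:push}(3). The class $P_m(c)$ comes from $E^0(BS_m)$. This module is spanned by transfers of Euler classes of representations of subgroups of a Sylow $p$-subgroup \cite[\S7]{HKR}. The Sylow subgroup is a product of iterated wreath products of $\ZZ/p$. The representations constructed there for such groups are monomial, with $p$-th roots of unity as entries, so they are defined over $k$.
\end{proof}

\section{The master space and its two-point function}\label{s:W}

\subsection{The master space}

Assume condition (2) of Theorem \ref{thm:B}. Put $P=\PP^1$ and $\bX=X\times P$. Choose a birational map
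\[
(\phi_0,\phi_1,\phi_2):\bX\dashrightarrow S\times\PP^1\times\PP^1
\]
with $S$ projective. Each $\phi_i$ is given by sections of a line bundle $L_i$ whose base locus does not dominate $X$. Multiplying these by a section of a sufficiently ample bundle on $X$, we may assume that $L_i$ is globally generated. Let $I_i$ be the base ideal. Let $U\subseteq X$ be a dense open subset over which all the $I_i$ are trivial.

Let $T$ act on another projective line, with tangent character $\chi$ at $0$. Let
\[
W\longrightarrow\bX\times\PP^1
\]
be an equivariant principalization of the three ideals $I_i+I_{\bX\times0}$. It is smooth and projective over $k$. It is an isomorphism over $U\times P\times\PP^1$ and over the complement of $0\in\PP^1$. We identify $\bX$ with the fibre of $W$ at $\infty$. The closure $\widetilde\bX$ of $U\times P\times0$ is a component of $W^T$, so it is smooth.

Let $\Lambda\subset\operatorname{Hom}(\Pic W,\ZZ)$ be the monoid of classes of effective curves on $W_\CC$. We write $\gamma'\leq\gamma$ if $\gamma-\gamma'\in\Lambda$. Each class has finitely many predecessors. Let $\deg\gamma$ be the degree with respect to the pullback of a fixed ample bundle on $\bX$. Let $\epsilon$ be the class of a general line $\{y\}\times\PP^1$, so that $\deg\epsilon=0$.

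Choose a general complex point $w\in\widetilde\bX$, with image $x\in U$. Put $P_0=x\times P\times0$ and $P_\infty=x\times P\times\infty$.

\begin{lem}\label{lem:C}
There are a smooth rational curve $C\subset\widetilde\bX_\CC$ through $w$, with trivial normal bundle and class $\kappa\in\Lambda$, and an equivariant line bundle $\cL$ on $W$, such that:
\begin{enumerate}
\item $\cL$ is equivariantly trivial on $x\times P\times\PP^1$, and $\cL\cdot C$ is prime to $p$;
\item an effective one-cycle through $w$ of class at most $\kappa$ is equal to $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\cL_i=L_i\otimes(I_i+I_{\bX\times0})\cO_W$. Since $L_i$ is globally generated, $\cL_i$ is globally generated relative to $\PP^1$. On $\widetilde\bX$, the map $\phi_i$ is a morphism and $\cL_i=\phi_i^*\cO(1)$.

Let $C_1$ and $C_2$ be the fibres through $w$ of $(\phi_0,\phi_2)$ and $(\phi_0,\phi_1)$. They are smooth rational curves with trivial normal bundle in $\widetilde\bX$, and $\cL_i\cdot C_j=\delta_{ij}$ for $i,j\in\{1,2\}$. Let $a_i$ be the degree of $L_i$ on $P$, and let $b_j$ be the degree of $C_j\to P$. The bundle $\cL_i\otimes\cO_P(-a_i)$ is equivariantly trivial on $x\times P\times\PP^1$. Its degree on $C_j$ is $\delta_{ij}-a_ib_j$. The matrix $(a_ib_j)$ has rank at most one modulo $p$, so one of these degrees is prime to $p$. This gives $C$ and $\cL$.

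Say that $C=C_1$. A cycle of class at most $\kappa$ is contracted by $W\to\PP^1$. Its components therefore have degree zero for $\cL_0$ and $\cL_2$. A component through $w$ lies in $\widetilde\bX$ and is contracted by $(\phi_0,\phi_2)$, so it is $C$. There is no room for other components.
\end{proof}

\subsection{Poles and residues}

Let $\cT_i$ be the tangent line at the $i$-th marked point of a stable map. For $u\in E^0_\TT(W)=E^0([W/T]\times B\Gm)$, write $u_2$ for its pullback along $(\ev_2,\cT_2)$. The \emph{two-point function} is
\[
J(u)=u+\sum_{\gamma\neq0}Q^\gamma\,\ev_{1*}\Bigl(\frac{u_2}{e(\zeta\otimes\cT_1)}\Bigr)\in\Sigma^{-1}E^0_\TT(W)[[\Lambda]],
\]
where we push forward from $\RM_{0,2}(W,\gamma)$. We extend $J$ to $E^0_\TT(W)[\Lambda]$ linearly in the variables $Q^\gamma$.

Put $V=E^0(P)/\mm$, a vector space of dimension two over $\FF_p$. Let $\mathbb K$ be the fraction field of $\FF_p[[\lambda,z]]$. Restricting $J(u)$ to $P_0$ and to $P_\infty$ and reducing modulo $\mm$, we obtain
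\[
f_0(u),\ f_\infty(u)\in(V\otimes\mathbb K)[[\Lambda]].
\]
A subscript $\gamma$ will denote the coefficient of $Q^\gamma$. For $j\geq1$, put $\pi_j=[j]z-_F\lambda$. The elements $\lambda,z,\pi_1,\pi_2,\dots$ are pairwise non-associated primes of $\FF_p[[\lambda,z]]$.

\begin{prop}\label{prop:res}
The coefficient $f_\infty(u)_\gamma$ has poles only along $z$ and along those $\pi_j$ with $j\epsilon\leq\gamma$. The poles along $\pi_j$ are at most simple. The coefficients of $f_0(u)$ have no pole along $\pi_j$, and on the divisor $\lambda=[j]z$ we have
\begin{equation}\label{eq:res}
\pi_j\,f_\infty(u)_\gamma=\frac{f_0(u)_{\gamma-j\epsilon}}{\prod_{-j<i\leq j,\ i\neq0}[i]z}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:div}, $e(\zeta\otimes\cT_1)$ divides a product of classes $e(\chi^a\zeta^b)$ with $b\neq0$. Hence there is no pole along $\lambda$.

Apply Proposition \ref{prop:loc} over $P_0$ and $P_\infty$. The normal complexes contribute denominators $[a]\lambda$, which modulo $\mm$ are units times powers of $\lambda$. There are two kinds of fixed stable maps.

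In the first kind, the component carrying the first marked point maps into $W^T$. Then $T$ acts trivially on $\cT_1$. The remaining denominators are classes $[b]z$, which give poles along $z$ only.

In the second kind, this component is a cover of some degree $j$ of a line $\{y\}\times\PP^1$, totally ramified over $0$ and $\infty$. Over $P_0$ we then have $\cT_1^j=\chi$. The remaining denominator is $[j]z+_F\lambda$, which is prime to all the $\pi_i$. Over $P_\infty$ we have $\cT_1^j=\chi^{-1}$, and the remaining denominator is $\pi_j$. This proves the assertions about the poles.

It remains to compute the last contribution. The cover, modulo $T$, is classified by $B\widetilde T$. Here $\widetilde T=\Gm$ has a standard character $\theta$, the tangent line of the cover over $0$, and $\theta^j=\chi$. The rest of the curve is a fixed stable map of class $\gamma-j\epsilon$ with first point on $P_0$, or just the second marked point.

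The tangent bundle of $W$ along the line is $\cO(2)\oplus\cO^{n+1}$. So the deformations of the cover which fix its first point have characters $\theta^i$, for $-j<i\leq j$ and $i\neq0$. The smoothing of the node is $\theta\otimes\cT_1'$, where $\cT'_1$ is the tangent line of the rest of the curve. Put $y=e(\theta)$, and let $q:B\widetilde T\to BT$ be the projection. Integrating first over the rest of the curve, we find the contribution
\[
q_*\Bigl(\frac{g(y)}{z-_Fy}\Bigr),\qquad
g(y)=\frac{J(u)_{\gamma-j\epsilon}|_{P_0,\ \lambda=[j]y,\ z=y}}{\prod_{-j<i\leq j,\ i\neq0}[i]y}.
\]

Put $s=z-_Fy$, so that $\pi_j=[j]s$. Multiplying the contribution by $\pi_j$ gives $q_*(g(y)\,[j]s/s)$. Restrict to the subgroup $\chi=\zeta^j$ of $\TT$. There $q$ becomes the trivial $\mu_j$-gerbe, and $[j]s/s$ is the transfer of $1$ along the section $\theta=\zeta$ \cite[Prop.~4.2]{Qu}. By Proposition \ref{prop:push}(1), the result is $g(z)$.
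\end{proof}

\begin{lem}\label{lem:pole}
There is an integer $\nu\geq0$ such that the restriction of $f_0(e(\cL))_\kappa$ to $w$ is $(\cL\cdot C)\,\lambda^\nu/z$.
\end{lem}

\begin{proof}
The divisor $\widetilde\bX$ is a component of multiplicity one of a fibre of $W\to\PP^1$. Its normal bundle $N$ thus has degree $-\nu\leq0$ on $C$, and $T$ acts on it by $\chi$.

By Lemma \ref{lem:C}(2), the stable maps of class $\kappa$ with first point at $w$ are parametrized by the position of the second point on $C$. They have no other infinitesimal deformations. The obstruction bundle is constant with fibre $H^1(C,N(-w))$, so its Euler class is $\lambda^\nu$. Finally, $e(\cL)|_C$ is $\cL\cdot C$ times the class of a point, and $e(\zeta\otimes\cT_1)$ restricts to $z$ at a point.
\end{proof}

\subsection{Localization along the fibre at infinity}

For $i=1,2$, let $\cV^i_\gamma\subseteq\RM_{0,i}(W,\gamma)^T$ be the open and closed substack where the first marked point is an isolated point of the preimage of $\bX$. We call these stable maps \emph{tails}. Let $N$ be the moving part of the relative tangent complex of $\ev_1$ to $W$. Pushing forward along $\ev_1:\cV^i_\gamma\to\bX$, we define
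\[
t_\gamma=\ev_{1*}\frac{1}{e(N)\,e(\zeta\otimes\cT_1)},\qquad
\widehat u=u|_{\bX}+\sum_{\gamma\neq0} Q^\gamma\,\ev_{1*}\frac{u_2}{e(N)\,e(\zeta\otimes\cT_1)},
\]
using $\cV^1_\gamma$ and $\cV^2_\gamma$ respectively.

Let $A'$ be the localization of $A$ at the classes $e(\chi^a\zeta^b)$ with $a\neq0$. On a tail the bundle $\cT_1$ is moving. So by Lemma \ref{lem:div}, $t_\gamma$ and the coefficients of $\widehat u$ lie in $E^0(\bX)\otimes A'$. Note that the elements of $A'/\mm$ have no pole along $z$.

Let $\beta\in\operatorname{Hom}(\Pic\bX,\ZZ)$, and let $\mathbf m=(m_\gamma)$ be a finitely supported family of natural numbers, with $(\beta,\mathbf m)\neq0$. Put
\[
\cN_{\beta,\mathbf m}=\Bigl[\RM_{0,2+\sum m_\gamma}(\bX,\beta)\Big/\prod_\gamma S_{m_\gamma}\Bigr].
\]
For $a\in E^0(\bX)\otimes A'$, pushing forward from these stacks, we define
\begin{equation}\label{eq:theta}
\Theta(a)=\sum_{\beta,\mathbf m}Q^{\beta+\sum m_\gamma\gamma}\ \ev_{1*}\Bigl(\frac{a_2\prod_\gamma P_{m_\gamma}(t_\gamma)}{e(\zeta\otimes\cT_1)}\Bigr).
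\end{equation}
The power operations use the evaluation maps and tangent lines at the unordered points, as in Lemma \ref{lem:pow}. For a fraction we set $P_m(t/d)=P_m(t)/P_m(d)$. This makes sense because $P_m(d)$ is the Euler class of a moving bundle. The same remark applies to the denominator of $a_2$. The operator $\Theta$ is $E^0$-linear and has no constant term in $Q$.

\begin{prop}\label{prop:tree}
We have $J(u)|_\bX=\widehat u+\Theta(\widehat u)$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:loc} over $\bX$. Given a fixed stable map, consider the connected component of the preimage of $\bX$ which contains the first marked point. The maps for which it is a point give $\widehat u-u|_\bX$.

Otherwise this component is a stable map to $\bX$. Since the source is a tree, each connected component of the remainder is a tail attached at one node. The second marked point lies either on the component in $\bX$ or on one distinguished tail. The other tails are unordered; let $m_\gamma$ be the number of those of class $\gamma$. Gluing identifies this part of the fixed locus with the fibre product of $\cN_{\beta,\mathbf m}$, of the stacks $[(\cV^1_\gamma)^{m_\gamma}/S_{m_\gamma}]$, and of the stack of distinguished tails if there is one.

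The normal bundle of $\bX$ in $W$ is trivial, and $\cO(-p_1)$ has no cohomology on a curve of genus zero. So the component in $\bX$ does not contribute to the normal complex. That complex is the sum, over the tails, of their complexes $N$ and of the lines which smooth their nodes. Its Euler class is therefore the product of the factor for the distinguished tail and of the power operations applied to the factors for the others. Pushing forward to $\cN_{\beta,\mathbf m}$ by Proposition \ref{prop:push}(1) and (3) gives \eqref{eq:theta} with $a=\widehat u$.
\end{proof}

\section{Deforming the ruling}\label{s:proof}

In this section we prove Theorem \ref{thm:B}. Adjoining the $p$-th roots of unity to $k'$ is an extension of degree prime to $p$, so we may assume that $k'$ contains them. Put $\bX'=X'\times P$.

\subsection{$R$-equivalence and the choice of the height}

Only finitely many rational homology classes on $\bX_\CC$ are effective and of degree at most $\deg\kappa$. Transport them to $\bX'$, and let $b$ bound their degrees with respect to an ample bundle on $\bX'$. Let $M$ be the coarse moduli space of nonconstant two-pointed stable maps of genus zero to $\bX'$ of degree at most $b$, together with a copy of $\bX'$ which accounts for the constant maps. None of this depends on $E$. We now choose the height so that
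\begin{equation}\label{eq:h}
p^h-1>\dim M+n+1 .
\end{equation}

\begin{lem}\label{lem:R}
\leavevmode
\begin{enumerate}
\item The two evaluations of a point of $M(K)$ are $R$-equivalent over $K$.
\item Let $Z\to X'$ be a morphism from a smooth connected variety. If the generic point of $Z$, viewed as a point of $X'(k'(Z))$, moves into $Y$ at $p$, then so does every point of $Z$, over its residue field.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The point gives a stable map over $\overline K$ whose isomorphism class is Galois invariant. Consider the chain of components joining the two marked points. Each gives a morphism from $(\PP^1,0,\infty)$, with Galois invariant isomorphism class. If this morphism is nonconstant, its automorphism group is a finite subgroup of $\Gm$. The induced morphism on the quotient has no automorphisms, so it descends to $K$, together with its two points.

(2) Using a regular system of parameters, we reduce to specialization along a discrete valuation ring. An extension of its fraction field of degree prime to $p$ has a place of residue degree prime to $p$. Let $R$ be the valuation ring of this place. A morphism to $X'$ from the generic fibre of $\PP^1_R$ extends after blowing up closed points. The sections $0$ and $\infty$ are then joined in the special fibre by a chain of projective lines over the residue field. So $R$-equivalence specializes, and so does membership in the closed set $Y$.
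\end{proof}

From now on we suppose, for a contradiction, that the generic point of $X'$ does not move into $Y$ at $p$.

\subsection{A regularity principle}

Let $\rho:E^0(\bX)\to V$ be the restriction to $x\times P$ modulo $\mm$. Let $\mathcal A\subseteq E^0(\bX)$ be the span of the classes of smooth projective $k$-varieties mapping to $\bX$.

By the projective bundle formula and \eqref{eq:deg}, $\mathcal A$ is spanned by $1$, by $[X\times0]$, and by the classes $[Z\times P]$ and $[Z\times0]$ with $Z\to X$ non-dominant. The first two map to a basis of $V$, and $\rho$ kills the others. Hypothesis (1) of Theorem \ref{thm:B} thus has two consequences after transport to $\bX'$:
\begin{itemize}
\item the elements of $\mathcal A$ are algebraic over $k'$;
\item modulo $\mm$, the elements of $\mathcal A\cap\ker\rho$ are combinations of classes $[Z\to\bX']$, with $Z$ a resolution of a subvariety of $Y\times P$.
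\end{itemize}

\begin{prop}\label{prop:van}
Let $a\in(\mathcal A\cap\ker\rho)\otimes A'$. Then $\rho\,\Theta(a)_\gamma=0$ whenever $\deg\gamma\leq\deg\kappa$.
\end{prop}

\begin{proof}
The stacks of tails are defined over $k$. So by Proposition \ref{prop:alg}, the classes $t_{\gamma'}$ lie in $\mathcal A\otimes A'$. We now regard them simply as cohomology classes and transport them along the deformation.

Split the terms of \eqref{eq:theta} according to the homology class of the curve. Each piece is deformation invariant, by Proposition \ref{prop:push}(1) applied to the relative stack of stable maps over small open subsets of the base. We may therefore compute $\Theta(a)_\gamma$ on $\bX'$.

There we use the stable maps of degree at most $b$ whose class pairs with $\Pic\bX$ as $\beta$ does. This includes every class that occurs on $\bX$, and the other classes contribute zero. The resulting stacks $\cN'_{\beta,\mathbf m}$ are defined over $k'$. Indeed, by the first consequence above, each class in $\Pic\bX$ has a nonzero multiple which becomes the class of a $k'$-divisor.

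We may assume that $a$ is a multiple of $[Z\to\bX']$, where $Z$ resolves a subvariety of $Y\times P$. By Lemma \ref{lem:pow}, each term of $\Theta(a)_\gamma$ is, up to a denominator in $\Sigma$, the pushforward along $\ev_1$ of an algebraic class on
\[
\cN'_{\beta,\mathbf m}\times_{\ev_2,\bX'}Z .
\]
Forgetting the unordered points maps the truncation of this stack to $M\times_{\ev_2,\bX'}Z$. By Proposition \ref{prop:alg}, it now suffices to show that $\rho[\widetilde D\to\bX']=0$ for each subvariety $D$ of this scheme, mapped to $\bX'$ by $\ev_1$.

By \eqref{eq:h} we have $\dim D<p^h-1$. So by \eqref{eq:deg} and \eqref{eq:small}, the class $[\widetilde D\to\bX']$ vanishes modulo $\mm$ unless $D$ is generically finite over its image. In that case it is congruent to the degree times the class of a resolution of the image. Hence $\rho[\widetilde D\to\bX']\neq0$ forces $D$ to be generically finite of degree prime to $p$ over $\bX'$ or over $X'$.

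By Lemma \ref{lem:R}(1), the generic point of $X'$ is then $R$-equivalent to a point of $Y$ over $k'(D)$. So it moves into $Y$ at $p$. In the case of $\bX'$, we use here Lemma \ref{lem:R}(2) to specialize to $X'\times0$. This contradicts our assumption.
\end{proof}

Put $\Pi_j=\pi_1\cdots\pi_j$, with $\Pi_0=1$. We call an element of $E^0_\TT(W)[\Lambda]$ algebraic if its coefficients are algebraic over $k$.

\begin{cor}\label{cor:reg}
Let $u$ be algebraic, and let $\deg\gamma\leq\deg\kappa$. Suppose that $f_\infty(u)_{\gamma'}=0$ for all $\gamma'<\gamma$. Then
\[
f_\infty(u)_\gamma\in\Pi_j^{-1}\,V[[\lambda,z]],
\]
where $j$ is the largest integer with $j\epsilon\leq\gamma$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:alg}, the coefficients of $\widehat u$ lie in $\mathcal A\otimes A'$. By Proposition \ref{prop:tree},
\[
f_\infty(u)=\rho(\widehat u)+\rho\,\Theta(\widehat u).
\]
By Proposition \ref{prop:van}, the last term vanishes at a class $\gamma'\leq\gamma$ if $\rho(\widehat u)$ vanishes at all classes smaller than $\gamma'$. It follows by induction that $\rho(\widehat u)_{\gamma'}=0$ for $\gamma'<\gamma$, and that $f_\infty(u)_\gamma=\rho(\widehat u)_\gamma$. This has no pole along $z$. We conclude by Proposition \ref{prop:res}.
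\end{proof}

\subsection{End of the proof}

We first show that every leading term allowed by Corollary \ref{cor:reg} occurs. A stable map of degree zero which meets $P_\infty$ covers a line $\{y\}\times\PP^1$. So for $v\in E^0_\TT(W)[Q^\epsilon]$, the only classes of degree zero which occur in $f_\infty(v)$ are multiples of $\epsilon$.

\begin{lem}\label{lem:v}
For each $j\geq0$ and $r\in V[[\lambda,z]]$, there is an algebraic $v_{j,r}\in E^0_\TT(W)[Q^\epsilon]$ such that
\[
f_\infty(v_{j,r})_{i\epsilon}=0\ \text{ for } i<j,\qquad f_\infty(v_{j,r})_{j\epsilon}=r/\Pi_j .
\]
\end{lem}

\begin{proof}
Lift $r$ to $\tilde r\in E^0(P)\otimes A$, and pull it back to $W$. For $j=0$, take $v_{0,r}=\tilde r$. For $j>0$ we use induction.

On the divisor $\lambda=[i]z$ we have $\pi_l=[l-i]z$. So if $f_\infty(v)_{i\epsilon}=r_i/\Pi_i$, then \eqref{eq:res} reads
\begin{equation}\label{eq:newton}
f_0(v)_0\equiv r_i\prod_{l=1}^i[l]z\pmod{\pi_i}.
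\end{equation}
Let $\xi$ be the pullback to $W$ of the equivariant class of $0\in\PP^1$. It restricts to $\lambda$ on $P_0$ and to $0$ on $P_\infty$. Start with
\[
v=\tilde r\,\xi\prod_{l=1}^{j-1}(\lambda-_F[l]z).
\]
Then $f_\infty(v)_0=0$ and $f_0(v)_0=r\prod_{l=0}^{j-1}(\lambda-_F[l]z)$. We will only add multiples of $Q^\epsilon$ to $v$, which does not change these two coefficients.

Let $1\leq i\leq j$, and suppose that $f_\infty(v)$ vanishes below $i\epsilon$. By Corollary \ref{cor:reg}, we have $f_\infty(v)_{i\epsilon}=r_i/\Pi_i$ with $r_i\in V[[\lambda,z]]$. If $i<j$, then \eqref{eq:newton} shows that $\pi_i$ divides $r_i$. Subtracting $Q^\epsilon v_{i-1,\,r_i/\pi_i}$ kills this coefficient. If $i=j$, then \eqref{eq:newton} shows that $\pi_j$ divides $r_j-r$. Subtracting $Q^\epsilon v_{j-1,\,(r_j-r)/\pi_j}$ gives the required element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
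Let $\nu$ be as in Lemma \ref{lem:pole}, and let $\Gamma$ be the finite set of classes $\gamma\leq\kappa+(\nu+1)\epsilon$. Order $\Gamma$ totally, first by $\deg$, then by the degree with respect to an ample bundle on $W$, and arbitrarily in case of a tie. This order refines $\leq$.

Start with $u=e(\cL)$. It vanishes on $x\times P\times\PP^1$, so $f_\infty(u)_\gamma=0$ when $\deg\gamma=0$. Let $\gamma$ be the first element of $\Gamma$ with $f_\infty(u)_\gamma\neq0$. By Corollary \ref{cor:reg}, this coefficient is $r/\Pi_j$ with $j\epsilon\leq\gamma$. Subtract $Q^{\gamma-j\epsilon}v_{j,r}$ from $u$. This kills the coefficient of $\gamma$. The only other coefficients that change are those of the classes $\gamma+i\epsilon$ with $i>0$ and those of classes of larger degree, and they all come later.

After finitely many steps we obtain
\[
u=e(\cL)-\sum_{\deg\gamma>0}Q^\gamma u_\gamma,\qquad u_\gamma\in E^0_\TT(W),
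\]
with $f_\infty(u)_\gamma=0$ for all $\gamma\in\Gamma$.

By Lemma \ref{lem:C}(2), no nonconstant stable map through $w$ has class smaller than $\kappa$. So the only term of the sum which contributes to $f_0(u)_\kappa$ at $w$ is $Q^\kappa u_\kappa$. By Lemma \ref{lem:pole},
\[
z\,f_0(u)_\kappa|_w=(\cL\cdot C)\,\lambda^\nu-z\,u_\kappa|_w\in\FF_p[[\lambda,z]].
\]
On the other hand, $f_\infty(u)_{\kappa+j\epsilon}=0$ for $1\leq j\leq\nu+1$. By \eqref{eq:res}, the series above is divisible by each of the primes $\pi_1,\dots,\pi_{\nu+1}$, and hence by their product. Setting $z=0$, we find that $\lambda^{\nu+1}$ divides $(\cL\cdot C)\lambda^\nu$ in $\FF_p[[\lambda]]$. This is absurd, because $\cL\cdot C$ is prime to $p$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Unirulings of coprime degrees}\label{ss:uni}

\begin{lem}\label{lem:uni}
If the generic point of $X'$ moves into a proper closed subset at $p$, then $X'$ has a uniruling of degree prime to $p$.
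\end{lem}

\begin{proof}
Let $K/k'(X')$ be the extension in question, and let $Z$ be a smooth projective model of $K$. For $y\in X'(K)$, let $d(y)$ be the degree of the rational map $Z\dashrightarrow X'$, which is zero if the map is not dominant. At one end of the chain $d$ is prime to $p$, and at the other it is zero. So some link of the chain has end points with $d(y_0)\not\equiv d(y_\infty)$ modulo $p$.

This link is a rational map $Z\times\PP^1\dashrightarrow X'$. Resolve it by blow-ups with smooth centres. The fibres over $0$ and $\infty$ are linearly equivalent, so they have the same degree over $X'$. Hence $d(y_0)-d(y_\infty)$ is an integral combination of the degrees of the exceptional divisors over $X'$. One of these degrees is prime to $p$, and the exceptional divisors are ruled.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We first check that $\MUa(X)\subseteq\MUa(X')$, using the Atiyah--Hirzebruch filtration. The leading term of a class of even degree lies in $H^{2i}(X',\ZZ)\otimes\MU^*$ for some $i$.

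In case (a), this term is algebraic. We subtract a combination of classes of resolutions of subvarieties and continue by induction.

In case (b), consider the classes whose Chern--Dold character has only Hodge classes of $X'$ as coefficients. They form a module containing $\MUa(X)$ and $\MUa(X')$. The leading term of such a class has integral Hodge classes as coefficients. These are algebraic, and the same induction applies.

By \eqref{eq:deg}, the classes of non-dominant morphisms to $X$ are generated by their members in the groups $\MU^{2i}(X(\CC))$ with $1\leq i\leq n$. They therefore form a finitely generated module. They restrict to zero at a point, so by \eqref{eq:deg} again they all lie in $\MUa(Y)$ for some $Y\subsetneq X'$. We conclude by applying Theorem \ref{thm:B} and Lemma \ref{lem:uni} to every prime.
\end{proof}

\subsection{Complete intersections}\label{ss:ci}

\begin{proof}[Proof of Corollary \ref{cor:C}]
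We may assume that $k$ is finitely generated, and embed it in $\CC$. Let $d_1\geq\dots\geq d_r$ be the degrees, and put $m=\lceil n/2\rceil-1$. Use coordinates $\ell,y_0,\dots,y_n,x_2,\dots,x_r$ on $\PP^{n+r}_\RR$, and consider the equations
\[
\ell^{d_1-2}(y_0^2+\dots+y_n^2-\ell^2)=0,\qquad \ell^{d_j-1}x_j=0\quad(2\leq j\leq r).
\]
They vanish on a real linear space $\PP^m\subset\{\ell=0\}$. If $d_1\geq3$, any such space will do. Otherwise $m\leq r-2$, and we take it inside $\{\ell=y_0=\dots=y_n=0\}$. In the real chart $\ell=1$, the equations cut out a sphere transversally.

Since $2m\leq n$, a general complete intersection of these degrees containing $\PP^m$ is smooth. A small perturbation thus gives a smooth real complete intersection $X'\supset\PP^m$ such that $X'(\RR)$ has a connected component disjoint from
\[
Y=X'\cap\{\ell=0\}.
\]
The family of all smooth complete intersections of these degrees gives a deformation from $X$ to $X'$.

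We check hypothesis (1) of Theorem \ref{thm:B}. Let $\eta$ be the hyperplane class. By the Lefschetz theorem, the cohomology of $X'$ is torsion free. The group $H^{2i}(X',\ZZ)\cap\mathbb Q\eta^i$ is generated by $\eta^i$ for $2i\leq n$, and by a linear subspace of $\PP^m$ for $2i>n$.

By the Lefschetz theorem and our assumption on the middle dimension, the Chern--Dold character of a class $[Z\to X]$ has its coefficients in $\mathbb Q[\eta]$. The same is true for the linear sections of $X'$ and for the linear subspaces of $\PP^m$. By induction on the leading term, $[Z\to X]$ is an $\MU^*$-linear combination of these classes. If $Z\to X$ is not dominant, the class $1$ does not occur. All the other classes lie in $\MUa(Y)$.

Suppose that $X\times\PP^1$ is birational to $S\times\PP^2$. By Theorem \ref{thm:B} with $p=2$ and Lemma \ref{lem:R}(2), every real point of $X'$ moves into $Y$ at $2$. The field $\RR$ has no nontrivial extension of odd degree, and $\PP^1(\RR)$ is connected. So every component of $X'(\RR)$ meets $Y$, which is a contradiction.
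\end{proof}

\begin{thebibliography}{BBPZ}

\bibitem[AMS]{AMS} M. Abouzaid, M. McLean, I. Smith, \emph{Gromov--Witten invariants in complex and Morava-local $K$-theories}, Geom. Funct. Anal. 34 (2024), 1647--1733.

\bibitem[An]{An} M. Ando, \emph{Isogenies of formal group laws and power operations in the cohomology theories $E_n$}, Duke Math. J. 79 (1995), 423--485.

\bibitem[BBPZ]{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[Ch]{Ch} M. C. Cheng, \emph{Poincar\'e duality in Morava $K$-theory for classifying spaces of orbifolds}, preprint (2013).

\bibitem[Gi1]{Gi1} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), 613--663.

\bibitem[Gi2]{Gi2} A. Givental, \emph{Permutation-equivariant quantum $K$-theory I, II}, preprints (2015).

\bibitem[GP]{GP} T. Graber, R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999), 487--518.

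\bibitem[GX]{GX} T. Gong, S. Xu, \emph{Irrationality of the first stabilization of a complex smooth cubic threefold}, arXiv:2609.21642.

\bibitem[HKR]{HKR} M. Hopkins, N. Kuhn, D. Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13 (2000), 553--594.

\bibitem[HLR]{HLR} J. Hu, T.-J. Li, Y. Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008), 231--275.

\bibitem[Ho]{Ho} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[HPT]{HPT} B. Hassett, A. Pirutka, Y. Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. 220 (2018), 341--365.

\bibitem[HS]{HS} M. Hovey, H. Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996), 3579--3585.

\bibitem[Ir]{Ir} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

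\bibitem[Kh1]{Kh1} A. A. Khan, \emph{Intersection theory on derived stacks}, arXiv:1909.01332.

\bibitem[Kh2]{Kh2} A. A. Khan, \emph{Lisse extensions of weaves}, arXiv:2501.04114.

\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995), 241--249.

\bibitem[KT]{KT} M. Kontsevich, Y. Tschinkel, \emph{Specialization of birational types}, Invent. Math. 217 (2019), 415--432.

\bibitem[LM]{LM} M. Levine, F. Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem[MR]{MR} E. Mann, M. Robalo, \emph{Brane actions, categorifications of Gromov--Witten theory and quantum $K$-theory}, Geom. Topol. 22 (2018), 1759--1836.

\bibitem[Qu]{Qu} D. Quillen, \emph{Elementary proofs of some results of cobordism theory using Steenrod operations}, Adv. Math. 7 (1971), 29--56.

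\bibitem[Ru]{Ru} Y. Ruan, \emph{Virtual neighborhoods and pseudo-holomorphic curves}, Turkish J. Math. 23 (1999), 161--231.

\bibitem[Sch]{Sch} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019), 1171--1199.

\bibitem[TZ]{TZ} Y. Tschinkel, Z. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[Vo]{Vo} C. Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. 201 (2015), 207--237.

\bibitem[Ya]{Ya} G. Yan, \emph{Equivariant localization for $K(n)$-local Gromov--Witten invariants with applications to Gopakumar--Vafa invariants}, arXiv:2611.30975.

\bibitem[Zh]{Zh} Y. Zhu, \emph{Norm coherence for descent of level structures on formal deformations}, arXiv:1706.03445.

\end{thebibliography}

\end{document}
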